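# Linear-Size Sparsifiers for Matrix Block Norms and Sums of Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf A\in\mathbb R^{k\times n}$ have its rows partitioned into blocks $S_1,\dots,S_m$. Manoj and Ovsiankin showed, for several ranges of exponents, that $\sum_i\|\mathbf A_{S_i}x\|_{p_i}^p$ is $(1\pm\varepsilon)$-approximated by a reweighted sum of $O_p(\varepsilon^{-2}n^{\max(1,p/2)}P(\log n)^2\log(n/\varepsilon))$ of its terms, where $P=\max(1,\max_i\min(p_i,\log|S_i|))$. For every $0<p<2$ and all $p_i\ge p$, we reduce this to $O_p(\varepsilon^{-2}nP^{\max(0,p-1)})$, and we prove a matching lower bound. For $p\le1$ the inner norms can be arbitrary. In particular, every sum of seminorms on $\mathbb R^n$ has a sparsifier with $O(n/\varepsilon^2)$ terms.

For $p\ge2$ and constant $\varepsilon$, we show that $O_p(n^{p/2}(P+\log n))$ block Lewis samples suffice. This is optimal among all sparsifiers when $\log n\le P\le\sqrt n$.

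## 1 Introduction

Many objectives in regression and graph algorithms are sums of a very large number of terms in comparatively few variables. It is natural to ask how many terms must be kept to preserve the objective at every point.

We study this question for matrix block norms. Fix $\mathbf A\in\mathbb R^{k\times n}$ with rows $a_1,\dots,a_k$, a partition $S_1,\dots,S_m$ of $[k]$, an outer exponent $p\in(0,\infty)$, and inner exponents $p_i\in(0,\infty]$. Put
$$f_i(x)=\|\mathbf A_{S_i}x\|_{p_i}^p,\qquad F=\sum_{i=1}^m f_i,\qquad P=\max\Big(1,\max_i\min(p_i,\log|S_i|)\Big).$$

**Problem 1** (Sparsification). Given $0<\varepsilon\le1/2$, find $\beta\in\mathbb R^m_{\ge0}$ with few nonzero entries such that
$$(1-\varepsilon)F(x)\le\sum_i\beta_if_i(x)\le(1+\varepsilon)F(x)\qquad\text{for all }x\in\mathbb R^n.$$

We call $\beta$ an *$\varepsilon$-sparsifier* and its support size its *size*. We use the same terms for any nonnegative functions $f_i$.

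The main theorem of Manoj and Ovsiankin [MO25] gives, by independent sampling, sparsifiers of size
$$O_p\big(\varepsilon^{-2}n^{\max(1,p/2)}\,P\,(\log n)^2\log(n/\varepsilon)\big).\tag{1.1}$$
It applies if $p\ge1$ and all $p_i\ge2$, or if $p\ge1/\log n$ and the $p_i$ are all equal to $p$ or all equal to $2$.

### 1.1 Our results

Our main result covers every case of (1.1) with $p<2$. It removes all three logarithms and lowers the power of $P$.

**Theorem 1** (Block norms, $p<2$). *Let $0<p<2$ and $p_1,\dots,p_m\ge p$. Then $F$ has an $\varepsilon$-sparsifier of size*
$$O_p\big(\varepsilon^{-2}\,n\,P^{\max(0,p-1)}\big).$$

Much of the proof applies to general seminorms. A seminorm $N$ has *type 2 with constant $T\ge1$* if $\mathbb E\,N(\sum_rs_rx_r)^2\le T^2\sum_rN(x_r)^2$ for all finite families $(x_r)$ and independent uniform signs $s_r$.

**Theorem 2** (General seminorms). *Let $N_1,\dots,N_m$ be seminorms on $\mathbb R^n$.*

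- *If $0<p\le1$, then $\sum_iN_i^p$ has an $\varepsilon$-sparsifier of size $O_p(n/\varepsilon^2)$.*
- *If $1<p<2$ and each $N_i$ has type 2 with constant $T$, then it has one of size $O_p(nT^{2(p-1)}/\varepsilon^2)$.*

Theorems 1 and 2 are proved in Section 5.1. They are existence results, and we give no efficient algorithm. Independent sampling cannot attain them, since it needs $\Omega(n\log n)$ samples already for $\mathbf A=\mathbf I_n$ with singleton blocks.

For the remaining cases of (1.1), we sharpen the analysis of the distribution used in [MO25].

**Theorem 3** (Sampling, $p\ge2$). *Let $p,p_1,\dots,p_m\ge2$, let $\rho$ be the block Lewis distribution (Fact 2.2), and put $\Lambda=\log(2\min(n,1/\varepsilon))$. Draw $i_1,\dots,i_M$ independently from $\rho$, where*
$$M\ge C_p\,\varepsilon^{-2}n^{p/2}\Big(\big(P+\log(n/\varepsilon)\big)\Lambda+\log(1/\delta)\Big).$$
*With probability at least $1-\delta$, we have $(1-\varepsilon)F\le\frac1M\sum_hf_{i_h}/\rho_{i_h}\le(1+\varepsilon)F$.*

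Theorem 3 is proved in Section 5.2. Our last result, proved in Section 5.3, shows that these powers of $P$ are necessary.

**Theorem 4** (Lower bound). *Let $p>0$, $\varepsilon\le1/C_p$, and $C_p\log(1/\varepsilon)\le P\le\sqrt n$. There is an instance with all $p_i=\infty$ and $|S_i|\le2^P$ for which every $\varepsilon$-sparsifier has size*
$$\Omega_p(\varepsilon^{-2})\cdot\begin{cases}n&p\le1,\\ nP^{p-1}&1\le p\le2,\\ n^{p/2}P&p\ge2.\end{cases}$$

In this range, Theorem 1 is optimal in $n$, $P$ and $\varepsilon$ simultaneously. Theorem 3 is within a factor $O_p(\Lambda)$ of optimal when also $P\ge\log n$. We do not close the remaining gap for $p\ge2$.

Taking $P=\sqrt n$ shows that for $p>1$, sums of $p$th powers of arbitrary seminorms can require $\Omega_p(n^{(p+1)/2})$ terms. So the range $p\le1$ in the first part of Theorem 2 cannot be enlarged.

**Applications.** As observed in [JLLS23], the Lovász extension of a symmetric submodular function vanishing on $\emptyset$ is a seminorm. Theorem 2 therefore gives sparsifiers of size $O(n/\varepsilon^2)$ for sums of such functions on $n$ elements, including hypergraph cut functions. Applied in dimension $n+1$, it also gives coresets of this size for minimizing $\sum_i\|\mathbf A_{S_i}x-b_{S_i}\|_2$.

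**Outline.** Section 2 collects background. Section 3 bounds a Rademacher width associated with the $f_i$. Section 4 converts width bounds into sparsifiers and proves a concentration estimate for $p\ge2$. Section 5 proves the four theorems.

### 1.2 Notation and definitions

We write $|\cdot|$ for the Euclidean norm and $\log$ for the logarithm to base 2. Constants, including those hidden by $\lesssim$, depend only on $p$. The letter $s$ denotes a vector of independent uniform signs, and $G$ denotes a standard Gaussian vector. Entropy $H$, differential entropy $h$ and mutual information $I$ use natural logarithms.

Let $f=(f_1,\dots,f_m)$ consist of nonnegative, positively $p$-homogeneous functions. The finite sums $\sum_rf(x_r)$ form a convex cone $\mathcal C(f)\subseteq\mathbb R^m_{\ge0}$. The *width* of $f$ is
$$\mathcal R(f)=\mathbb E\sup\{\langle s,v\rangle:v\in\mathcal C(f)\cap[0,1]^m\}.$$

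### 1.3 Technical overview

**Partial coloring.** Suppose $\mathcal R(f)\le\sqrt{Dm}$. By duality, a random signed sum of the $f_i$ is dominated by a nonnegative combination of total weight $O(\sqrt{Dm})$. If this also holds for subfamilies, a single optimization problem spreads that weight evenly. We can then delete a constant fraction of the terms with error $O(\sqrt{D/m})$.

**Volume.** For $p=1$, we bound the width using the volume of the set of linear functionals lying below $\sum_iw_iN_i$. Monotonicity of mixed volumes makes this volume convex in each $w_i$.

**Stable sketches.** For other $p<2$, a maximizer $v(s)=\sum_rf(x_r)$ may involve many points $x_r$. We compress them into a $p$-stable vector $\sum_r\xi_rx_r\in\mathbb R^n$. After smoothing or rounding, this vector carries only $O(n)$ information about $s$. Three independent copies nevertheless give an unbiased estimate of each $v_i(s)$ with controlled variance. Hence $v(s)$ cannot correlate strongly with $s$.

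### 1.4 Prior results, related works, and connections

**Single rows.** When all $|S_i|=1$, linear size is known for $p=2$ [BSS12], for $p=1$ by Reis and Rothvoss [RR26], and for $1<p<2$ by Dai and Kosov [DK26b]. See [EW26a] for an equal-weight version with $0<p\le2$, and [BLM89, DKM26, EW26b] for $p>2$. We claim no improvement for single rows. These results do not require the rows of a block to share a weight. Dai and Kosov [DK26a] propose extending their sampling bounds to powers of Euclidean block norms as a further direction.

**Sums of norms.** Jambulapati, Lee, Liu and Sidford [JLLS23] sparsify sums of arbitrary norms, and powers of uniformly smooth norms, with polylogarithmic losses. For sums of norms, three logarithms remain after the resolution of the KLS conjecture [BKL26]. They also obtain size $\widetilde O(n^{2-1/p})$ for $p$th powers of arbitrary norms when $1\le p\le2$. Theorem 4 shows that this exponent is sharp at $p=2$.

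For $p=2$, the chaining method of [Lee23, JLLS23] gives size roughly $\varepsilon^{-2}nP\log n$. Theorem 3 improves on it when $\Lambda\ll\min(P,\log n)$. For hypergraph energies, Liu and Zhang [LZ26] give $O(\varepsilon^{-2}n\log n)$, which we do not improve.

**Sources of the techniques.**

- The volume functional in Section 3.1, and its separate convexity for segments, come from [RR26]. So does the plan of deriving two-sided colorings from hereditary one-sided estimates.
- Optimizing a random linear function and taking a union bound over tight constraints follows [Rot17, ES18].
- Stable sketches are due to Indyk [Ind06], and the estimator in Section 3.2 is due to Li [Li08]. Combining Lewis position with the Brascamp–Lieb inequality is Ball's idea [Bal91].
- Section 4.2 combines Talagrand's theorem on uniformly convex sets with a truncation in the spirit of Haviv and Regev [HR16].
- The lower bound uses the polynomial designs of [NW94].

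**Summary.** The table omits the factor $\varepsilon^{-2}$ and writes $L=\log(n/\varepsilon)$.

| $p$ | Inner norms | Earlier bound | This work |
|---|---|---|---|
| $1$ | arbitrary | $nL\log^2n$ [JLLS23, BKL26] | $n$ |
| $(0,2)$ | all $p_i=p$ or all $p_i=2$ | $nL\log^2n$ [MO25] | $n$ |
| $(1,2)$ | $p_i\ge2$ | $nPL\log^2n$ [MO25] | $nP^{p-1}$ |
| $(2,\infty)$ | $p_i\ge2$ | $n^{p/2}PL\log^2n$ [MO25] | $n^{p/2}(P+L)\Lambda$ |

## 2 Preliminaries

Passing to the quotient by the common kernel of the $f_i$ can only lower $n$. We therefore always assume that $F(x)>0$ for $x\ne0$, and we discard zero rows.

### 2.1 Linear algebra background

**Fact 2.1** (Lewis position [Lew78, SZ01]). For any $p>0$, after a linear change of variables, $a_j=c_j^{1/p}u_j$ with $|u_j|=1$, $c_j>0$ and $\sum_jc_ju_ju_j^\top=\mathbf I_n$. In particular, $\sum_jc_j=n$.

**Fact 2.2** (Block Lewis position [JLLS23, Lemma 4.2], [MO25, Section 3.2]). Let $p,p_i\ge2$. After a linear change of variables, the numbers $\omega_i=\|(|a_j|)_{j\in S_i}\|_{p_i}$ satisfy $\sum_i\omega_i^p=n$, and $|x|\le n^{1/2-1/p}F(x)^{1/p}$ for all $x$. The block Lewis distribution is $\rho_i=\omega_i^p/n$.

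### 2.2 Convex geometry background

For a continuous function $\varphi$ on the unit sphere, let $W[\varphi]=\{y:\langle y,x\rangle\le\varphi(x)\text{ for all }|x|=1\}$.

**Fact 2.3** (Aleksandrov's lemma [Sch14, Sections 5.1 and 7.5]). Let $\varphi>0$, and let $N$ be the support function of a compact convex set $K$. Then
$$\frac{d}{dt}\Big|_{t=0}\operatorname{vol}W[\varphi+tN]=n\,\mathsf V(W[\varphi],\dots,W[\varphi],K).$$
The mixed volume $\mathsf V$ is nonnegative and is monotone under inclusion in each argument.

**Fact 2.4** (Geometric Brascamp–Lieb inequality [Bal91]). For $c_j,u_j$ as in Fact 2.1 and integrable $g\ge0$, we have $\int_{\mathbb R^n}\prod_jg(\langle u_j,y\rangle)^{c_j}\,dy\le(\int_{\mathbb R}g)^n$.

**Fact 2.5** ([Tal14, Theorem 4.1.4], combined with the dual Sudakov inequality). For any norm $\|\cdot\|$ on $\mathbb R^n$, the Euclidean unit ball has successively finer partitions $\mathcal A_j$ with $|\mathcal A_0|=1$, $|\mathcal A_j|\le2^{2^j}$ and
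$$\sup_x\sum_{j\ge0}2^j\Delta_j(x)^2\lesssim(\mathbb E\|G\|)^2.$$
Here $\Delta_j(x)$ is the $\|\cdot\|$-diameter of the cell of $\mathcal A_j$ containing $x$.

### 2.3 Probability background

**Fact 2.6** (Stable laws [ST94], [Sat99, Corollary 8.9]). Let $0<p<2$, and let $\xi,\xi_1,\xi_2,\dots$ be independent with characteristic function $e^{-|u|^p}$.

1. We have $\Pr[|\xi|>u]\lesssim u^{-p}$.
2. There is a positive random variable $A$, independent of $G$, with $\mathbb E|\ln A|\lesssim1$, such that $\sqrt AG$ has characteristic function $e^{-|a|^p}$.
3. Let $\varphi:\mathbb R^n\to\mathbb R$ be bounded, continuous and zero near the origin. For finitely many $x_r$,
$$\lim_{t\downarrow0}\frac1t\,\mathbb E\,\varphi\Big(t^{1/p}\sum_r\xi_rx_r\Big)=c_p\sum_r\int_{\mathbb R}\varphi(ux_r)\frac{du}{|u|^{1+p}}.$$

The next lemma is a variant of an inequality in [RZ16].

**Lemma 2.7.** *Let $Z$ be jointly distributed with $s$, and let $U(Z)\in\mathbb R^m$ be square integrable. Then*
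$$\mathbb E\langle s,U(Z)\rangle\le\sqrt{2\,I(s;Z)\,\mathbb E|U(Z)|^2}.$$

*Proof of Lemma 2.7.* Under the product of the marginals, $\exp(\lambda\langle s,U\rangle-\lambda^2|U|^2/2)$ has mean at most 1. The Donsker–Varadhan inequality gives $\lambda\mathbb E\langle s,U\rangle-\lambda^2\mathbb E|U|^2/2\le I(s;Z)$ under the joint law. Optimize over $\lambda>0$. ∎

## 3 Width estimates

This section proves the following bounds.

**Theorem 3.1.** *Let $0<p<2$. We have $\mathcal R(f)\lesssim\sqrt{Kmn}$ in each of these cases.*

- *(a) $p=1$, the $f_i=N_i$ are seminorms, and $K=1$.*
- *(b) $f_i(x)=\|\mathbf A_{S_i}x\|_p^p$ and $K=1$.*
- *(c) $f_i=N_i^p$ for seminorms $N_i$. Here either $p<1$ and $K=1$, or $p>1$, each $N_i$ has type 2 with constant $T$, and $K=T^{2(p-1)}$.*

### 3.1 Width for sums of seminorms

For $w\in\mathbb R^m$, put $N_w=\sum_iw_iN_i$ and $V(w)=\operatorname{vol}W[N_w]$. Let $\Omega$ be the set of $w$ for which $N_w>0$ on the unit sphere. It is an open convex cone containing the all-ones vector.

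**Lemma 3.2.** *The function $V$ is continuous, positively $n$-homogeneous, and positive exactly on $\Omega$. It is log-concave on $\Omega$ and convex in each coordinate separately on $\mathbb R^m$.*

*Proof of Lemma 3.2.* Homogeneity and positivity on $\Omega$ are immediate. For $w,w'\in\Omega$ and $\lambda\in[0,1]$,
$$W[N_{\lambda w+(1-\lambda)w'}]\supseteq\lambda W[N_w]+(1-\lambda)W[N_{w'}].$$
By Brunn–Minkowski, $V$ is log-concave on $\Omega$, and hence continuous there. Since $N_w$ is even, $W[N_w]$ lies in the slab $|\langle y,x\rangle|\le N_w(x)$ for each unit vector $x$. These sets are also locally uniformly bounded in $w$. So $V$ vanishes outside $\Omega$ and tends to zero at its boundary.

Fix $w$ and $i$. The set of $t$ with $w+te_i\in\Omega$ is open and upward closed, and the bodies $W[N_w+tN_i]$ increase with $t$. By Fact 2.3, the derivative of $V(w+te_i)$ is nonnegative and nondecreasing on this set. The function is continuous and is zero elsewhere, so it is convex. ∎

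*Proof of Theorem 3.1(a).* Let $b\in\Omega$ maximize $V(b)e^{-|b|^2/2}$. Optimality along the ray through $b$ gives $|b|^2=n$. If $b+u\in\Omega$ and $0<t\le1$, log-concavity and optimality give
$$t\ln\frac{V(b+u)}{V(b)}\le\ln\frac{V(b+tu)}{V(b)}\le t\langle b,u\rangle+\frac{t^2|u|^2}2.$$
Letting $t\downarrow0$ yields $V(b+u)\le V(b)e^{\langle b,u\rangle}$.

Take $G$ in $\mathbb R^m$. Applying Jensen's inequality one coordinate at a time,
$$V(b)\le\mathbb EV(b+G)\le V(b)\,\mathbb E\big[e^{\langle b,G\rangle}\mathbf 1_\Omega(b+G)\big]=V(b)\,e^{n/2}\Pr[G+2b\in\Omega].$$
Thus the 1-Lipschitz function $\operatorname{dist}(G+2b,\Omega)$ vanishes with probability at least $e^{-n/2}$. By Gaussian concentration, its mean is at most $\sqrt n$. Hence $\mathbb E\operatorname{dist}(G,\Omega)\le3\sqrt n$.

For $w\in\Omega$ and $v\in\mathcal C(f)\cap[0,1]^m$, we have $\langle w,v\rangle\ge0$, and therefore $\langle-G,v\rangle\le\sqrt m\,|w-G|$. Minimize over $w$ and compare Rademacher with Gaussian averages. This gives $\mathcal R(f)\le3\sqrt{\pi/2}\,\sqrt{mn}$. ∎

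### 3.2 Width for $\ell_p$ blocks

For parts (b) and (c), fix an arbitrary map $s\mapsto v(s)\in\mathcal C(f)\cap[0,1]^m$. It suffices to bound $\mathbb E\langle s,v(s)\rangle$.

Use the coordinates of Fact 2.1, and let $c(i)=\sum_{j\in S_i}c_j$. Write $\frac nmv(s)=\sum_rf(x_r)$, where the $x_r$ depend on $s$. Given $s$, draw
$$Z=\sum_r\xi_rx_r+\sqrt AG$$
with all the random variables independent. Its conditional characteristic function is $e^{-\psi_s(a)}$, where $\psi_s(a)=\sum_r|\langle a,x_r\rangle|^p+|a|^p$. Moreover,
$$\sum_{j\in S_i}\psi_s(a_j)=\frac nmv_i(s)+c(i),\qquad\text{and so}\qquad\sum_jc_j\psi_s(u_j)\le2n.\tag{3.1}$$

**Lemma 3.3.** *We have $I(s;Z)\lesssim n$.*

*Proof of Lemma 3.3.* Conditioning further on the $\xi_r$ and $A$ gives
$$h(Z\mid s)\ge\frac n2\mathbb E\ln(2\pi eA)\ge-Cn.$$
Put $\Psi(y)=\sum_jc_j|\langle u_j,y\rangle|^{p/2}$. Fact 2.4 gives $\ln\int e^{-\Psi}\le Cn$. Given $s$, the variable $\langle a,Z\rangle$ is distributed as $\psi_s(a)^{1/p}\xi$. So (3.1) and Cauchy–Schwarz give
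$$\mathbb E\Psi(Z)\lesssim\mathbb E\sum_jc_j\psi_s(u_j)^{1/2}\le\sqrt2\,n.$$
By Gibbs' inequality, $h(Z)\le\mathbb E\Psi(Z)+\ln\int e^{-\Psi}\le C'n$. Finally, $I(s;Z)=h(Z)-h(Z\mid s)$. ∎

*Proof of Theorem 3.1(b).* Let $Z_1,Z_2,Z_3$ be copies of $Z$ that are independent given $s$. Then $I(s;Z_1,Z_2,Z_3)\le3I(s;Z)\lesssim n$. Let $J=\{i:c(i)\le2n/m\}$, and for $i\in J$ define
$$U_i=(\mathbb E|\xi|^{p/3})^{-3}\sum_{j\in S_i}\prod_{e=1}^3|\langle a_j,Z_e\rangle|^{p/3}.$$
Put $U_i=0$ for $i\notin J$.

For $i\in J$, (3.1) gives $\mathbb E[U_i\mid s]=\frac nmv_i(s)+c(i)\le3n/m$. Since $\mathbb E|\xi|^{2p/3}<\infty$, Minkowski's inequality also gives $\mathbb E[U_i^2\mid s]\lesssim(n/m)^2$. The constants $c(i)$ are uncorrelated with $s$, so Lemma 2.7 yields
$$\mathbb E\sum_{i\in J}s_iv_i(s)=\frac mn\mathbb E\langle s,U\rangle\lesssim\sqrt{mn}.$$
Thus $\mathcal R(f)\le C\sqrt{mn}+\mathcal R((f_i)_{i\notin J})$. At most $m/2$ indices lie outside $J$. Repeat the argument on those indices and sum the geometric series. ∎

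### 3.3 Width for powers of seminorms

If $m<K$, then $\mathcal R(f)\le m\le\sqrt{Km}$, so assume $m\ge K$. Write $v(s)=\sum_rf(x_r)$ and, given $s$, let
$$Y_t=t^{1/p}\sum_r\xi_rx_r.$$
We first bound the tails of $N_i(Y_t)$. We then express $v(s)$ through bounded statistics of three copies of $Y_t$, and bound the correlation of those statistics with $s$.

**Lemma 3.4.** *There is a constant $C_0\ge1$ such that, for every $s$ and $i$,*
$$\Pr[N_i(Y_t)>u\mid s]\le C_0t/u^p\qquad\text{whenever }u^p\ge C_0Kt.$$
*Consequently, this probability is at most $C_0Kt/u^p$ for every $u>0$.*

*Proof of Lemma 3.4.* Fix $s$, write $N=N_i$, and rescale so that $u=1$. Put $X_r=t^{1/p}\xi_rx_r$. Since $\sum_rN(x_r)^p\le1$, we have $\sum_r\Pr[N(X_r)>a]\lesssim ta^{-p}$ for all $a>0$. Integrating gives
$$\sum_r\mathbb E\big[N(X_r)^2\mathbf 1_{N(X_r)\le a}\big]\lesssim ta^{2-p}.\tag{3.2}$$
Let $Y'=\sum_rX_r\mathbf 1_{N(X_r)\le1}$. Then $\Pr[Y'\ne Y_t]\lesssim t$. The Efron–Stein inequality and (3.2) give $\operatorname{Var}N(Y')\lesssim t$.

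If $p<1$, the triangle inequality gives $\mathbb EN(Y')\lesssim t\int_0^1a^{-p}da\lesssim t$. If $p>1$, split the summands at $N(X_r)=a:=T^{-2}$. Use the triangle inequality for the larger summands. For the smaller ones, which are independent and symmetric, use type 2 and (3.2). This gives
$$\mathbb EN(Y')\lesssim ta^{1-p}+T\sqrt{ta^{2-p}}=Kt+\sqrt{Kt}.$$
In both cases $\mathbb EN(Y')\le1/2$ when $Kt\le1/C_0$ and $C_0$ is large enough. Chebyshev's inequality completes the proof. ∎

Let $\phi(u)=\min(1,\max(0,u-1))$. For $\mathbf y=(y_1,y_2,y_3)\in\mathbb R^{3n}$, define $\Phi(\mathbf y),\Theta(\mathbf y)\in\mathbb R^m$ by
$$\Phi_i(\mathbf y)=\phi(N_i(y_1)),\qquad\Theta_i(\mathbf y)=\sum_{E\subseteq\{1,2,3\}}(-1)^{|E|+1}\phi\Big(N_i\Big(\sum_{e\in E}y_e\Big)\Big).$$
Let $\mathbf Y_t$ consist of three copies of $Y_t$ that are independent given $s$.

**Lemma 3.5.** *There is $\kappa=\kappa(p)>0$ such that, for every $\tau>0$,*
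$$\kappa\,v(s)=\int_0^\tau\frac{\mathbb E[\Theta(\mathbf Y_t)\mid s]}{3t^2}dt+\int_\tau^{2\tau}\frac{\mathbb E[\Phi(\mathbf Y_t)\mid s]}{t^2}dt-\int_{2\tau}^{3\tau}\frac{\mathbb E[\Phi(\mathbf Y_t)\mid s]}{t^2}dt,$$
*where the first integral is improper at zero.*

*Proof of Lemma 3.5.* Fix $s$ and $i$, and let $g(t)=\mathbb E\phi(N_i(Y_t))/t$. By Fact 2.6(3) and homogeneity, $g(0+)=\kappa'v_i(s)$ for a constant $\kappa'>0$. A sum of $j$ independent copies of $Y_t$ is distributed as $Y_{jt}$. Therefore
$$\mathbb E\Theta_i(\mathbf Y_t)=3t\,\big(g(t)-2g(2t)+g(3t)\big).$$
A change of variables gives
$$\int_a^\tau\big(g(t)-2g(2t)+g(3t)\big)\frac{dt}t=\Big(\int_a^{2a}-\int_{2a}^{3a}-\int_\tau^{2\tau}+\int_{2\tau}^{3\tau}\Big)g(t)\frac{dt}t.$$
As $a\downarrow0$, the first two terms on the right together tend to $g(0+)\ln(4/3)$. Take $\kappa=\kappa'\ln(4/3)$. ∎

From now on, set $\tau=1/(108C_0K)$ and $\ell=\lceil m/K\rceil\le2m/K$. For $t\le3\tau$, the first bound of Lemma 3.4 applies to all $u\ge1/6$.

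**Lemma 3.6.** *For $t\le3\tau$, $\Gamma\in\{\Phi,-\Phi,\Theta\}$ and $0<\delta\le1$,*
$$\mathbb E\langle s,\Gamma(\mathbf Y_t)\rangle\lesssim\sqrt{n\ln(2/\delta)\,\big(\mathbb E|\Gamma(\mathbf Y_t)|^2+\ell\delta\big)}.$$

*Proof of Lemma 3.6.* Put $\bar N_i(\mathbf y)=\sum_eN_i(y_e)$ and
$$d(\mathbf y)=\frac1\ell\max_{|J|=\ell}\sum_{i\in J}\bar N_i(\mathbf y)^{p/2}.$$
Then $d(\mathbf y-\mathbf y')$ is a metric on $\mathbb R^{3n}$. A ball of radius $R$ has volume proportional to $R^{6n/p}$.

Lemma 3.4 gives $\Pr[\bar N_i(\mathbf Y_t)>u]\lesssim tu^{-p}$ for $u\ge1/2$. With $B=\{i:\bar N_i(\mathbf Y_t)>1/2\}$, it follows that
$$\mathbb E|B|\lesssim mt\lesssim\ell,\qquad\mathbb Ed(\mathbf Y_t)\le1+\frac1\ell\,\mathbb E\sum_{i\in B}\bar N_i(\mathbf Y_t)^{p/2}\lesssim1.\tag{3.3}$$

For $j\ge0$, let $\delta_j=4^{-j-1}\delta$. Take a maximal $\delta_j$-separated subset of $\mathbb R^{3n}$, and list its points in nondecreasing order of $d$. Let $Q_j$ be the first listed point within distance $\delta_j$ of $\mathbf Y_t$. By comparing volumes, its index $\iota$ is at most $(3+2d(\mathbf Y_t)/\delta_j)^{6n/p}$. Gibbs' inequality with the weights $6/(\pi^2\iota^2)$, followed by Jensen's inequality and (3.3), gives
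$$H(Q_j)\le1+2\,\mathbb E\ln\iota\lesssim n\ln(1/\delta_j).\tag{3.4}$$

We next bound the rounding error. The function $\Gamma_i$ vanishes where $\bar N_i\le1$, and
$$|\Gamma_i(\mathbf y)-\Gamma_i(\mathbf y')|^2\le49\min(1,\bar N_i(\mathbf y-\mathbf y'))^2\le49\,\bar N_i(\mathbf y-\mathbf y')^{p/2}.$$
Since $\delta_j\le1/4$, the set $B'=\{i:\bar N_i(\mathbf Y_t-Q_j)>1/2\}$ has fewer than $\ell$ elements. Both $\Gamma_i(\mathbf Y_t)$ and $\Gamma_i(Q_j)$ vanish for $i\notin B\cup B'$. Splitting $B\cup B'$ into sets of size at most $\ell$ gives
$$\mathbb E|\Gamma(\mathbf Y_t)-\Gamma(Q_j)|^2\le49(\mathbb E|B|+2\ell)\delta_j\lesssim\ell\delta_j.\tag{3.5}$$

Hence $\Gamma(\mathbf Y_t)=\Gamma(Q_0)+\sum_j(\Gamma(Q_{j+1})-\Gamma(Q_j))$ in $L_2$. Apply Lemma 2.7 to each term, with $Z=Q_0$ or $Z=(Q_j,Q_{j+1})$, and use $I(s;Z)\le H(Z)$. By (3.4) and (3.5), the first term satisfies the claimed bound. The others contribute at most a constant times
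$$\sum_j\sqrt{n\ell\delta_j\ln(1/\delta_j)}\lesssim\sqrt{n\ell\delta\ln(2/\delta)}.\qquad∎$$

*Proof of Theorem 3.1(c).* We have $\mathbb E|\Phi(\mathbf Y_t)|^2\le\mathbb E|B|\lesssim\ell$. By Lemma 3.6 with $\delta=1$, the last two integrals in Lemma 3.5 contribute $O_p(K\sqrt{n\ell})$ to $\kappa\,\mathbb E\langle s,v(s)\rangle$.

For the first integral, pair each set $E$ not containing $e$ with $E\cup\{e\}$. This shows that $|\Theta_i(\mathbf y)|\le4\min(1,N_i(y_e))$ for each $e$. Also, $\Theta_i(\mathbf y)=0$ unless some $N_i(y_e)$ exceeds $1/3$.

Put $\gamma=1-p/2\in(0,1)$, and note that $p(1+\gamma)<2$. For $t\le\tau$, conditional independence and Lemma 3.4 give
$$\begin{aligned}\mathbb E[\Theta_i(\mathbf Y_t)^2\mid s]&\le48\Pr[N_i(Y_t)>1/3\mid s]\int_0^12u\,\Pr[N_i(Y_t)>u\mid s]^2\,du\\&\lesssim t\int_0^1u\Big(\frac{Kt}{u^p}\Big)^{1+\gamma}du\lesssim t(Kt)^{1+\gamma}.\end{aligned}$$
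So $\mathbb E|\Theta(\mathbf Y_t)|^2\lesssim\ell(Kt)^{2+\gamma}$. Apply Lemma 3.6 with $\delta=(Kt)^{2+\gamma}$. The first integral then contributes at most a constant times
$$\sqrt{n\ell}\int_0^\tau(Kt)^{1+\gamma/2}\sqrt{\ln\frac2{Kt}}\,\frac{dt}{t^2}\lesssim K\sqrt{n\ell}.$$
Since $K\sqrt{n\ell}\le\sqrt{2Kmn}$, Theorem 3.1 follows. ∎

## 4 Partial coloring and concentration analysis

### 4.1 From width to sparsifiers

**Theorem 4.1.** *Let $\mathcal F$ be a class of nonnegative, positively $p$-homogeneous functions that is closed under multiplication by positive scalars. Let $D\ge1$, and suppose that $\mathcal R(f)\le\sqrt{Dm}$ for every $m$ and every $f\in\mathcal F^m$. Then every finite sum of members of $\mathcal F$ has an $\varepsilon$-sparsifier of size $O(D/\varepsilon^2)$.*

The proof iterates the following step.

**Lemma 4.2.** *There are absolute constants $\alpha,m_0>0$ with the following property. Under the hypotheses of Theorem 4.1, if $f\in\mathcal F^m$ and $m\ge m_0$, then some $z\in[-1,1]^m$ has at least $\alpha m/4$ coordinates equal to $-1$ and satisfies*
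$$\Big|\sum_iz_if_i\Big|\le\frac{32}\alpha\sqrt{D/m}\,\sum_if_i.$$

*Proof of Lemma 4.2.* Call $(z,\mu)\in\mathbb R^m\times\mathbb R^m_{\ge0}$ *valid* if $|\langle z,f(x)\rangle|\le\langle\mu,f(x)\rangle$ for all $x$. Valid pairs form a closed convex cone. Put $R=4\sqrt{Dm}$.

Fix $J\subseteq[m]$, let $f'=(f_i)_{i\notin J}$, and define
$$\chi_J(z)=\sup\Big\{\sum_{i\notin J}z_iv_i:v\in\mathcal C(f'),\ v\le\mathbf 1\Big\}.$$
The point $v=0$ satisfies the constraints $v\le\mathbf 1$ strictly. Lagrange duality therefore gives $\mu\ge0$, supported outside $J$, such that
$$\chi_J(z)=\|\mu\|_1+\sup_{v\in\mathcal C(f')}\sum_{i\notin J}(z_i-\mu_i)v_i.$$
A finite supremum of a linear function over a cone is zero. Hence $\|\mu\|_1=\chi_J(z)$ and $\sum_{i\notin J}z_if_i\le\sum_i\mu_if_i$.

Call a sign vector $z$ *$J$-good* if $\chi_J(z)+\chi_J(-z)\le R$. By Markov's inequality, at least half of all sign vectors are $J$-good. For large $m$, the bounded differences inequality shows that all but an $e^{-m/128}$ fraction lie within Hamming distance $m/8$ of a $J$-good vector. Choose $\alpha\le1/4$ small enough for a union bound over all $J$ with $|J|\le\alpha m$. We obtain one sign vector $\sigma$ that is this close to a $J$-good vector for every such $J$.

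For each such $J$, set the $J$-coordinates of that good vector to zero, and add its two dual vectors. This gives a valid pair $(z^J,\mu^J)$ that vanishes on $J$ and satisfies
$$\langle\sigma,z^J\rangle\ge m-m/4-\alpha m\ge m/2,\qquad\|\mu^J\|_1\le R.$$

Now put $\theta=8R/(\alpha m)$, and maximize
$$\langle\sigma,z\rangle-\frac m{4R}\|\mu\|_1$$
over valid pairs with $z\in[-1,1]^m$ and $\mu\in[0,\theta]^m$. At a maximizer, let $J=\{i:|z_i|=1\text{ or }\mu_i=\theta\}$. If $|J|\le\alpha m$, adding a small positive multiple of $(z^J,\mu^J)$ preserves feasibility and increases the objective. So $|J|>\alpha m$.

The maximum is nonnegative, which forces $\|\mu\|_1\le4R$. Thus at most $\alpha m/2$ coordinates have $\mu_i=\theta$, and at least $\alpha m/2$ have $|z_i|=1$. Replace $z$ by $-z$ if necessary. Validity and $\mu_i\le\theta$ give the error bound. ∎

*Proof of Theorem 4.1.* While more than $CD/\varepsilon^2$ terms remain, apply Lemma 4.2, replace each $f_i$ by $(1+z_i)f_i$, and delete the terms with $z_i=-1$. The number of terms decreases geometrically. Hence the relative errors sum to $O(\varepsilon/\sqrt C)$, which is at most $\varepsilon/2$ for large $C$. The total distortion then lies in $[1-\varepsilon,1+\varepsilon]$. ∎

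### 4.2 Concentration for $p\ge2$

**Lemma 4.3.** *Let $p\ge2$, $L\ge1$ and $0<\eta\le1/2$. Let $N_1,\dots,N_M$ be seminorms on $\mathbb R^n$ with $N_h\le|\cdot|$ and $\mathbb E\max_hN_h(G)\le\sqrt L$. Let $X$ be a subset of the Euclidean unit ball on which $\sum_hN_h^p\le\Sigma$. Then*
$$\mathbb E\sup_{x\in X}\Big|\sum_hs_hN_h(x)^p\Big|\lesssim\sqrt{\Sigma L\log(2\min(n,1/\eta))}+\eta\Sigma.$$

*Proof of Lemma 4.3.* Apply Fact 2.5 to $\|x\|=\max(\max_hN_h(x),|x|/\sqrt n)$. By a volume bound, the unit ball also has partitions $\mathcal E_j$ into at most $2^{2^j}$ cells of Euclidean diameter $O(2^{-2^j/n})$. For $j\ge2$, replace $\mathcal A_j$ by the common refinement of the original $\mathcal A_{j-2}$ and $\mathcal E_0,\dots,\mathcal E_{j-2}$. Use the trivial partition for $j=0,1$. The cardinality bounds still hold, and now
$$\sum_j2^j\Delta_j(x)^2\lesssim L,\qquad\Delta_j(x)\lesssim2^{-2^{j-2}/n}.\tag{4.1}$$

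Fix $x\in X$, and abbreviate $\Delta_j=\Delta_j(x)$ and $t_h=N_h(x)\le1$. Let $b_{j,h}$ be the infimum of $N_h$ over the level-$j$ cell of $x$. Define
$$d_{j,h}=(b_{j+1,h}^p-b_{j,h}^p)\,\mathbf 1[\Delta_j>\eta b_{j,h}].$$
The sequence $b_{j,h}$ increases from $0$ to $t_h$, and $t_h\le b_{j,h}+\Delta_j$. Once the indicator is zero, it stays zero. Telescoping therefore gives
$$0\le t_h^p-\sum_jd_{j,h}\le p\eta\,t_h^p.$$
These errors total at most $p\eta\Sigma$.

The vector $d_j\in\mathbb R^M$ depends only on the level-$(j+1)$ cell of $x$. By Hoeffding's inequality and a union bound, the supremum of $|\langle s,d_j\rangle|/(2^{j/2}|d_j|)$ over all $j$ and all cells with $d_j\ne0$ has mean $O(1)$. It remains to bound $\sum_j2^{j/2}|d_j|$ uniformly in $x$.

Since $2p-2\ge p$ and $t_h\le1$,
$$d_{j,h}^2\le p^2t_h^p\min(\Delta_j,t_h)^2\,\mathbf 1[\Delta_j\ge\eta t_h/2].\tag{4.2}$$
In particular, $|d_j|\le p\sqrt\Sigma\,\Delta_j$. Use Cauchy–Schwarz for $2^j\le4n^2$, and the second bound in (4.1) for larger $j$. This gives $\sum_j2^{j/2}|d_j|\lesssim\sqrt{\Sigma L\log(2n)}$.

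For the other bound, put $\delta_j=\sup_{i\ge j}2^{(i-j)/4}\Delta_i$. Then $\delta_j\ge\Delta_j$, $\delta_{j+1}\le2^{-1/4}\delta_j$, and $\sum_j2^j\delta_j^2\lesssim L$. Omit indices with $\delta_j=0$, for which $d_j=0$. By (4.2) and the geometric decay of $\delta_j$,
$$\sum_j\frac{|d_j|^2}{\delta_j^2}\le p^2\sum_ht_h^p\sum_{j:\,\delta_j\ge\eta t_h/2}\min(1,t_h/\delta_j)^2\lesssim\Sigma\log(2/\eta).$$
Cauchy–Schwarz now gives $\sum_j2^{j/2}|d_j|\lesssim\sqrt{\Sigma L\log(2/\eta)}$. ∎

## 5 Applications and lower bounds

### 5.1 Linear-size sparsifiers (Proof of Theorems 1 and 2)

*Proof of Theorem 2.* The classes in Theorem 3.1(a) and (c) are closed under multiplication by positive scalars. Apply Theorem 4.1 with $D=O_p(Kn)$. ∎

*Proof of Theorem 1.* We sparsify the blocks with $p_i>2$ and those with $p_i\le2$ separately.

For $q\ge2$, the type 2 constant of $\ell_q^d$ is $O(\sqrt{\min(q,\log2d)})$. This follows from Khintchine's inequality and the equivalence of the $\ell_q^d$ norms for $q\ge\log 2d$. So Theorem 2 handles the blocks with $p_i>2$, with $T^2\lesssim P$.

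If $p<p_i\le2$, then $\|y\|_{p_i}^p=c\,\mathbb E|\langle\zeta,y\rangle|^p$ for some $c>0$, where $\zeta$ has independent symmetric $p_i$-stable coordinates. Apply the uniform law of large numbers on the unit sphere. It gives a finite matrix $\mathbf B_i$ such that $\|\mathbf B_ix\|_p^p$ is within a factor $1\pm\varepsilon/10$ of $f_i(x)$ for all $x$. If $p_i=p$, take $\mathbf B_i=\mathbf A_{S_i}$.

Theorems 3.1(b) and 4.1 give an $(\varepsilon/10)$-sparsifier of $\sum_i\|\mathbf B_ix\|_p^p$ of size $O_p(n/\varepsilon^2)$, regardless of the sizes of the $\mathbf B_i$. The same weights form an $\varepsilon$-sparsifier of the original blocks. ∎

### 5.2 Block Lewis weight sampling (Proof of Theorem 3)

*Proof of Theorem 3.* Use the coordinates of Fact 2.2. Put $D=n^{p/2}$ and $N_i(y)=\|\mathbf A_{S_i}y\|_{p_i}/\omega_i$. Then
$$N_i(y)\le\max_{j\in S_i}|\langle a_j/|a_j|,y\rangle|\le|y|.$$
This gives $\mathbb EN_i(G)\lesssim\sqrt{\log 2|S_i|}$, while Jensen's inequality gives $\mathbb EN_i(G)\lesssim\sqrt{p_i}$. By Gaussian concentration, every choice of $M$ indices satisfies $\mathbb E\max_hN_{i_h}(G)\lesssim\sqrt{P+\log M}$.

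If $F(x)\le1$, then $y=n^{1/p-1/2}x$ lies in the unit ball, and $f_i(x)/\rho_i=DN_i(y)^p\le D$. Let
$$Z=\sup_{F(x)\le1}\Big|\frac1M\sum_h\frac{f_{i_h}(x)}{\rho_{i_h}}-F(x)\Big|.$$
Symmetrize, and apply Lemma 4.3 conditionally on the sample, with $\Sigma=M(1+Z)/D$ and $\eta=c\varepsilon$. We obtain
$$\mathbb EZ\lesssim\sqrt{\frac{D(P+\log M)\log(2\min(n,1/\eta))}M}\,\sqrt{1+\mathbb EZ}+\eta(1+\mathbb EZ).$$
Choosing $c$ small and then $C_p$ large makes $\mathbb EZ$ an arbitrarily small constant multiple of $\varepsilon$.

The summands lie in $[0,D]$ and have variance at most $D$. Talagrand's inequality for bounded empirical processes [BLM13, Chapter 12] therefore gives, with probability at least $1-\delta$,
$$Z\lesssim\mathbb EZ+\sqrt{D\ln(1/\delta)/M}+D\ln(1/\delta)/M.$$
With our choice of constants, $Z\le\varepsilon$ on this event. The theorem follows by homogeneity. ∎

### 5.3 The dependence on $P$ is necessary (Proof of Theorem 4)

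We build many clusters of blocks so that more than half of each cluster must be kept. The following sign patterns will detect missing blocks.

**Lemma 5.1.** *Let $b=gh$ for positive integers $g,h$. There is a set $\mathcal S=-\mathcal S\subseteq\{\pm1\}^b$ of size at most $he^{Cg}$ with the following property. If at least half of the coordinates of $u\in\mathbb R^b$ equal $-1$, then $\langle\sigma,u\rangle\ge b/(4\sqrt h)$ for some $\sigma\in\mathcal S$.*

*Proof of Lemma 5.1.* Split $u$ into $g$ pieces of length $h$. A piece with $t$ entries equal to $-1$ has norm at least $\sqrt t\ge t/\sqrt h$. So the norms of the pieces sum to at least $b/(2\sqrt h)$.

By the Paley–Zygmund inequality, a random signed sum of a piece is at least half its norm with probability at least $3/32$. Hence the halfspace $\{\sigma:\langle\sigma,u\rangle\ge b/(4\sqrt h)\}$ has measure at least $\eta=(3/32)^g$ in the cube.

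Halfspaces in $\mathbb R^b$ have VC dimension $b+1$. By the $\varepsilon$-net theorem [HW87], some set of $O((b/\eta)\log(1/\eta))$ sign vectors meets all halfspaces of measure at least $\eta$; this form of the bound is from [BEHW89]. Add the negatives of these vectors. ∎

*Proof of Theorem 4.* Put $d=\lceil p\rceil$, $\ell=\lfloor P/2\rfloor$, $g=\lfloor c\ell\rfloor$, $h=\lfloor c/\varepsilon^2\rfloor$ and $b=gh$, where $c=c(p)$ is small. For $C_p$ large, we have $g,h\ge1$ and $\ell\ge2d$, and the set from Lemma 5.1 satisfies $|\mathcal S|\le e^{\ell/16}$. By Hoeffding's inequality and a union bound, there are vectors $z(\sigma)\in\{\pm1\}^\ell$, for $\sigma\in\mathcal S$, with
$$|\langle z(\sigma),z(\sigma')\rangle|\le\ell/2\qquad(\sigma\ne\sigma').$$

**The construction.** Choose a prime $q\in[\ell,2\ell]$ if $p\le2$, and a prime $q\in[\sqrt n/2,\sqrt n]$ if $p>2$. In both cases $\ell\le q\le\sqrt n$. Take $X\subseteq\mathbb F_q$ of size $\ell\lfloor q/\ell\rfloor\ge q/2$, and a map $\pi:X\to[\ell]$ with fibers of equal size. Let $\mathcal Q$ consist of $\lfloor q^{\max(1,p)}\rfloor$ distinct polynomials over $\mathbb F_q$ of degree less than $d$.

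For $Q\in\mathcal Q$ and $z\in\{0,\pm1\}^\ell$, define
$$a_{Q,z}=|X|^{-1/2}\sum_{t\in X}z_{\pi(t)}\,e_{(t,Q(t))}\in\mathbb R^{q^2}.$$
Note that $\langle a_{Q,z},a_{Q,z'}\rangle=\langle z,z'\rangle/\ell$. For $Q\in\mathcal Q$ and $j\in[b]$, create an $\ell_\infty$ block $(Q,j)$ with the following rows:

- $a_{Q,z(\sigma)}$ for every $\sigma\in\mathcal S$ with $\sigma_j=1$;
- $\frac12a_{Q,z(\sigma)}$ for every $\sigma\in\mathcal S$ with $\sigma_j=-1$;
- $a_{Q,z}$ for every $z$ with at most $d$ nonzero entries.

Each block has at most $3^\ell\le2^P$ rows.

**The test vectors.** Let $x_\sigma=a_{Q,z(\sigma)}$. At $x_\sigma$, block $(Q,j)$ has norm $1$ if $\sigma_j=1$, and norm $1/2$ otherwise.

For $Q'\ne Q$, block $(Q',j)$ has norm exactly
$$|\{t\in X:Q(t)=Q'(t)\}|/|X|\le2(d-1)/q.$$
Indeed, no row gives a larger value, and a row of the third kind matches the signs on the intersection. This norm does not depend on $\sigma$, and it is zero when $p\le1$. It follows that $F(x_\sigma)\le b(1+(2d)^p)$.

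**Each cluster is needed.** Suppose that an $\varepsilon$-sparsifier $\beta$ vanishes on at least half of the blocks $(Q,j)$ for some $Q$. Put $u_j=\beta_{Q,j}-1$, and choose $\sigma$ by Lemma 5.1. Subtract the sparsifier's error at $x_{-\sigma}$ from its error at $x_\sigma$. All blocks with $Q'\ne Q$ cancel, leaving
$$(1-2^{-p})\frac b{4\sqrt h}\le(1-2^{-p})\langle\sigma,u\rangle\le2\varepsilon b\,(1+(2d)^p).$$
Since $\sqrt h\le\sqrt c/\varepsilon$, this is impossible for small $c$.

Finally, place $\lfloor n/q^2\rfloor$ copies of the construction on disjoint coordinates. Every $\varepsilon$-sparsifier has size at least
$$\lfloor n/q^2\rfloor\,|\mathcal Q|\,b/2\gtrsim\varepsilon^{-2}\,nP\,q^{\max(1,p)-2}.$$
Substituting $q\asymp P$ for $p\le2$ and $q\asymp\sqrt n$ for $p>2$ gives the three cases of Theorem 4. ∎
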